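\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}

\newcommand{\qbinom}[2]{\begin{bmatrix}#1 \\ #2\end{bmatrix}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\eop}{\hfill$\square$}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newtheorem{Ex}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Odd Fibonacci Zeta Values]{Irrationality of the Fibonacci
Zeta Value $\zeta_F(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the sum of the reciprocal cubes of the Fibonacci
numbers is irrational.  So are the sums of the reciprocal cubes and
of the reciprocal fifth powers of the Fibonacci numbers of even
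index.  These are special cases of a linear independence theorem for
Lucas sequences whose characteristic roots are real quadratic units.
The proof uses Hankel determinants built from Gaussian binomial
transforms of harmonic $q$-series.  The substitution $q\mapsto1/q$,
which underlies the duality for such series, acts here as Galois
conjugation.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:Intro}
Let $F_1=F_2=1$, $F_3=2,\dots$ be the Fibonacci numbers, and put
\[
   \zeta_F(s):=\sum_{m=1}^\infty\frac1{F_m^s}.
\]
In 1989, Andr\'e-Jeannin~\cite{AJ} proved that $\zeta_F(1)$ is
irrational, and Bundschuh and V\"a\"an\"anen~\cite{BV} later showed
that it does not lie in $\Q(\sqrt5)$.  The even values are modular in
origin.  Using Nesterenko's theorem, Duverney, Nishioka, Nishioka and
Shiokawa~\cite{DNNS} proved that $\zeta_F(2s)$ and
$\sum_m F_{2m-1}^{-s}$ are transcendental for every positive integer
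$s$.  Elsner, Shimomura and Shiokawa~\cite{ESS} proved that
$\zeta_F(2)$, $\zeta_F(4)$, $\zeta_F(6)$ are algebraically
independent.  See~\cite{Murty} for a survey.  These methods do not
apply to
\begin{equation}\label{open}
   \zeta_F(s)\qquad\text{and}\qquad
   \sum_{m=1}^\infty\frac1{F_{2m}^s},\qquad s=3,5,7,\dots,
\end{equation}
and as far as we know, none of these numbers has been shown to be
irrational.  The case of $\zeta_F(3)$ is the Fibonacci counterpart of
Ap\'ery's theorem.

The sums~\eqref{open} are harmonic $q$-series in which $q$ is a
quadratic unit.  For the related series
$\zeta_q(s)=\sum_l l^{s-1}q^l/(1-q^l)$ with $1/q$ an integer, Jouhet
and Mosaki~\cite{JM}, refining~\cite{KRZ}, used hypergeometric linear
forms to show that one of $\zeta_q(3)$, $\zeta_q(5)$, $\zeta_q(7)$,
$\zeta_q(9)$ is irrational.

A related result is Bradley's duality~\cite{Brad}, which expresses
each finite multiple harmonic $q$-series as a Gaussian binomial
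transform of a dual series.  Its simplest case is Dilcher's
identity~\cite{Dil}
\begin{equation}\label{Dilcher}
   \sum_{j=1}^n\frac{(-1)^{j+1}q^{j(j+1)/2+(s-1)j}}{(1-q^j)^s}
   \qbinom{n}{j}
   =\sum_{n\ge j_1\ge\cdots\ge j_s\ge1}\;
   \prod_{i=1}^s\frac{q^{j_i}}{1-q^{j_i}}.
\end{equation}
Extending an observation of Prodinger~\cite{Prod}, Bradley also
showed that binomial inversion combined with $q\mapsto1/q$ carries
each of his identities to the dual one.  For Fibonacci numbers, $1/q$
is the algebraic conjugate of $q$.  If one of the sums~\eqref{open}
were rational, then both the transforms of its tails and their
conjugates would be given by convergent series that we can estimate.

In this paper, we use this last observation to prove that $\zeta_F(3)$,
$\sum F_{2m}^{-3}$ and $\sum F_{2m}^{-5}$ are irrational.  The
transforms are assembled into Hankel determinants.  The use of such
determinants in irrationality proofs is not ours.  See
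B\'ezivin~\cite{Bez}, Zudilin~\cite{Zud}, and~\cite{KRVZ}, where their
cyclotomic factors are exploited.  The idea of a weight with many
simple poles, which makes the determinant a polynomial of high degree
in the constant under study, should be credited to Fauzan's work on
$\zeta(5)$~\cite{Fau}.

\section{Main Result}\label{sect:Main}
Throughout, $P$ and $Q$ are integers such that either $Q=-1$ and
$P\ne0$, or $Q=1$ and $|P|\ge3$.

\begin{Def}
Let $U_0=0$, $U_1=1$ and $U_{m+1}=PU_m-QU_{m-1}$.  For odd $s\ge1$,
put
\[
   \Lambda_s:=\sum_{m=1}^\infty\frac{Q^{m(s-1)/2}}{U_m^s}.
\]
\end{Def}

\begin{Thm}\label{thm:main}
If $Q=-1$, then $1,\Lambda_1,\Lambda_3$ are linearly independent over
$\Q$.  If $Q=1$, then $1,\Lambda_1,\Lambda_3,\Lambda_5$ are linearly
independent over $\Q$.
\end{Thm}

Replacing $P$ by $-P$ multiplies $U_m$ by $(-1)^{m-1}$, so the theorem
covers alternating and non-alternating sums alike.

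\begin{Ex}\label{ex:fib}
For $P=Q=-1$ we have $U_m=(-1)^{m-1}F_m$.  Thus
\[
   1,\qquad \sum_{m=1}^\infty\frac{(-1)^m}{F_m},\qquad
   \sum_{m=1}^\infty\frac1{F_m^3}
\]
are linearly independent over $\Q$.
\end{Ex}

\begin{Ex}
For $P=3$, $Q=1$ we have $U_m=F_{2m}$.  Thus
\[
   1,\qquad \sum_{m=1}^\infty\frac1{F_{2m}},\qquad
   \sum_{m=1}^\infty\frac1{F_{2m}^3},\qquad
   \sum_{m=1}^\infty\frac1{F_{2m}^5}
\]
are linearly independent over $\Q$.
\end{Ex}

\section{Special Cases}
Example~\ref{ex:fib} contains the result of the title.

\begin{Cor}
The number $\zeta_F(3)=2.1725\dots$ is irrational.
\end{Cor}

\begin{Cor}
Let $r$ be a positive integer and $\varepsilon=\pm1$.  Then
$\sum_{m\ge1}\varepsilon^mF_{rm}^{-3}$ is irrational.  If $r$ is even,
then so is $\sum_{m\ge1}\varepsilon^mF_{rm}^{-5}$.
\end{Cor}
\noindent{\bf Proof.}  With $P=F_{r-1}+F_{r+1}$ and $Q=(-1)^r$, we
have $F_{rm}=F_rU_m$.  Apply Theorem~\ref{thm:main} to $(P,Q)$ and to
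$(-P,Q)$. \eop

\begin{Rem}
Taking $(P,Q)=(-2,-1)$ shows in the same way that the sum of the
reciprocal cubes of the Pell numbers is irrational.
\end{Rem}

\section{Duality}\label{sect:dual}
Let $\alpha,\beta$ be the roots of $z^2-Pz+Q$, with $|\alpha|>1$.
They are units of the real quadratic field $K=\Q(\alpha)$, whose
conjugation we denote by a bar.  Put
\[
   q:=\beta/\alpha=Q\alpha^{-2},\qquad
   S_m:=\alpha^m-\beta^m=(\alpha-\beta)U_m,\qquad
   \omega_l:=\alpha^{-1}q^l\quad(l\in\Z).
\]
Then $|q|<1$, $\bar q=1/q$ and $\bar\omega_l=\omega_{-1-l}$.  Let
$\tau=1$ if $Q=-1$ and $\tau=2$ if $Q=1$, and let $k=2\tau+1$.

From now until the end of Section~\ref{sect:denom}, we suppose that
Theorem~\ref{thm:main} is false.  Since $(\alpha-\beta)^2\in\Z$, there
are integers $\gamma_0,\dots,\gamma_\tau$, not all zero, such that
\[
   X:=\sum_{m=1}^\infty t_m,\qquad\text{where}\quad
   t_m:=\sum_{i=0}^\tau\frac{\gamma_iQ^{im}}{S_m^{2i+1}},
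\]
is a rational multiple of $\alpha-\beta$.  In particular,
$\bar X=-X$ and $\bar t_m=-t_m$.  Implied constants may depend on $P$
and the $\gamma_i$.  The polynomial
\[
   p(l):=\sum_{i=0}^\tau\gamma_i\binom{l+i}{2i}
\]
is non-zero, integer-valued, of degree at most $k-1$, and satisfies
$p(-1-l)=p(l)$.  From
$\sum_{l\ge0}\binom{l+i}{2i}x^l=x^i/(1-x)^{2i+1}$ we get
\begin{equation}\label{tm}
   t_m=\sum_{l=0}^\infty p(l)\,\omega_l^m,\qquad m\ge1.
\end{equation}

\begin{Def}
For $l\in\Z$, let $\mu_l:=p(l)\,\omega_l/(1-\omega_l)$.  If
$G(x)=\sum_{l\in\Z}G_lx^l$ is holomorphic for $|q|<|x|<1$, put
$\mu(G):=\sum_{l\in\Z}G_l\,\mu_l$.
\end{Def}

Since $\mu_l\ll(1+|l|)^{k-1}\min(1,|q|^l)$, Cauchy's estimate shows
that the series converges and that
\begin{equation}\label{sup}
   |\mu(G)|\ll\max_{|x|=1/|\alpha|}|G(x)|.
\end{equation}
Define the tails
\[
   T_j:=X-\sum_{m=1}^jt_m\quad(j\ge0),\qquad
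   T_j:=T_{-1-j}\quad(j<0,\ \tau=2).
\]
Let $\mathscr R$ be the $K$-span of the powers $x^l$ ($l\in\Z$) and of
the fractions $1/(1-q^jx)$ for which $T_j$ is defined.

\begin{Lem}\label{lem:tails}
If $T_j$ is defined, then
$\mu\big(1/(1-q^jx)\big)=y_j$, where $y_j:=\alpha^jT_j$.
\end{Lem}
\noindent{\bf Proof.}  For $j\ge0$, we use $q^l=\alpha\omega_l$
and~\eqref{tm} to obtain
\[
   \sum_{l\ge0}q^{jl}\mu_l
   =\alpha^j\sum_{m\ge1}\sum_{l\ge0}p(l)\,\omega_l^{m+j}=\alpha^jT_j.
\]
If $\tau=2$, then $q=\alpha^{-2}$ and $\omega_{-1-l}=1/\omega_l$, so
$\mu_{-1-l}=-p(l)\sum_{m\ge0}\omega_l^m$ for $l\ge0$.  For $j\ge1$,
\[
   \mu\Big(\frac1{1-q^{-j}x}\Big)
   =-\sum_{l\ge0}q^{j(l+1)}\mu_{-1-l}
   =q^j\alpha^j\sum_{m\ge j}t_m=\alpha^{-j}T_{j-1},
\]
as required. \eop

The link with~\cite{Brad} is the partial fraction expansion
\begin{equation}\label{pf}
   \frac{(1-q)\cdots(1-q^n)}{(1-x)(1-qx)\cdots(1-q^nx)}
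   =\sum_{j=0}^n(-1)^jq^{j(j+1)/2}\qbinom{n}{j}\frac1{1-q^jx}.
\end{equation}
Expanding~\eqref{pf} in powers of $x-1$ gives~\eqref{Dilcher}.
Applying $\mu$ instead gives, on the right, the Gaussian binomial
transform of the sequence $y_j$.  We shall read denominators from the
right hand side and sizes from the left.  The effect of
$q\mapsto1/q$ is described by the involution
\[
   G^*(x):=x^{-1}\,\bar G(1/x),
\]
where the bar acts on the coefficients of $G\in K(x)$.

\begin{Prop}\label{prop:dual}
If $G\in\mathscr R$, then $\mu(G)\in K$ and
$\overline{\mu(G)}=\mu(G^*)$.
\end{Prop}
\noindent{\bf Proof.}  It suffices to check the spanning set.  We have
$(x^l)^*=x^{-1-l}$ and $\bar\mu_l=\mu_{-1-l}$.  Also
\[
   \Big(\frac1{1-q^jx}\Big)^*=\frac{-q^j}{1-q^jx},\qquad
   \bar y_j=-\beta^jT_j=-q^jy_j.
\]
Now apply Lemma~\ref{lem:tails}. \eop

\section{Proof of Theorem~\ref{thm:main}}\label{sect:proof}
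Let $n$ be a large integer.  Put
\[
   J:=\begin{cases}\{0,1,\dots,n-1\}&\text{if }\tau=1,\\
   \{-n,\dots,n-1\}&\text{if }\tau=2,\end{cases}
   \qquad N:=|J|=\tau n,\qquad b:=\lfloor N/2\rfloor,
\]
and
\[
   W(x):=x^{-b}\prod_{j\in J}\frac1{1-q^jx},\qquad
   M_i:=\mu(x^iW),\qquad
   \Delta_h:=\det(M_{r+s})_{0\le r,s<h},
\]
with $\Delta_0=1$.  By Proposition~\ref{prop:dual}, $\Delta_h\in K$.
The theorem is a consequence of the following three propositions, in
which $h$ is restricted to the range
\begin{equation}\label{range}
   N\le h\le N+k+1.
\end{equation}

\begin{Prop}\label{prop:size}
We have $|\Delta_h\bar\Delta_h|\le|\alpha|^{-\tau^2n^3+O(n^2)}$.
\end{Prop}

\begin{Prop}\label{prop:nonzero}
For some $h$ in the range~\eqref{range}, $\Delta_h\ne0$.
\end{Prop}

\begin{Prop}\label{prop:denom}
There is a non-zero $D\in K$ such that $D\Delta_h$ is an algebraic
integer and $|D\bar D|\le|\alpha|^{(c_\tau+o(1))n^3}$, where
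\[
   c_1=\frac{143}{15\pi^2}=0.965\dots,\qquad
   c_2=\frac1{\pi^2}\Big(\frac{1069}{27}-\frac{64}{147}\Big)=3.967\dots.
\]
\end{Prop}

Indeed, $c_\tau<\tau^2$ in both cases.  For large $n$ and suitable
$h$, the number $D\Delta_h$ is therefore a non-zero algebraic integer
whose norm is less than $1$ in absolute value, which is impossible.
We prove Propositions~\ref{prop:size} and~\ref{prop:nonzero} now, and
Proposition~\ref{prop:denom} in the next section.

\medskip
\noindent{\bf Proof of Proposition~\ref{prop:size}.}  On the circle
$|x|=|q|^{1/2}=1/|\alpha|$, we have, uniformly in $j\in\Z$,
\[
   |1-q^jx|\gg\max(1,|q|^j),\qquad |1-q^{-j}/x|\gg\max(1,|q|^{-j}).
\]
Moreover, $(x^iW)^*=x^{b-i-1}\prod_{j\in J}(1-q^{-j}/x)^{-1}$.  By
\eqref{sup} and Proposition~\ref{prop:dual}, for $0\le i\le2h-2$,
\[
   |M_i|\le e^{O(n)}\prod_{j\in J,\ j<0}|q|^{|j|},\qquad
   |\bar M_i|\le e^{O(n)}\prod_{j\in J,\ j>0}|q|^{j}.
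\]
Expanding the two determinants gives
$|\Delta_h\bar\Delta_h|\le e^{O(n^2)}|q|^{h\sum_{j\in J}|j|}$.  Finally,
$h=\tau n+O(1)$, $\sum_{j\in J}|j|=\tau n^2/2+O(n)$ and
$|q|=|\alpha|^{-2}$. \eop

\medskip
For non-vanishing we use a zero estimate of a kind familiar from the
theory of Pad\'e approximation.  It rests on a $q$-difference
equation for the formal series $M(y):=\sum_{i\ge0}M_iy^{-i-1}$.

\begin{Lem}\label{lem:qdiff}
There are polynomials $A$, $B$ of degree at most $2$ and a rational
function $\rho$, whose only finite pole is at $q$ and has order at
most $k$, such that the equation
\[
   \mathscr LR=\rho,\qquad\text{where}\quad
   (\mathscr LR)(y):=A(y)R(y)-(\alpha q)^{-1}B(y/q)R(y/q),
\]
is satisfied by $R=M$ and by no rational function $R$.
\end{Lem}
\noindent{\bf Proof.}  If $\tau=1$, put
\[
   A(x)=1-q^{n-1}x,\qquad B(x)=q^{-b}(1-x).
\]
If $\tau=2$, put
\[
   A(x)=(1-q^{n-1}x)(1-x/q),\qquad B(x)=q^{-b}(1-x)(1-q^{-n}x).
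\]
In both cases $A(qx)W(qx)=B(x)W(x)$.  The function $AW$ is holomorphic
for $|q|^2<|x|<1$, and $1/(AW)$ is a polynomial that does not vanish
at $q$.

Let $\theta=x\,d/dx$.  Since $\mu_l(1-\omega_l)=\alpha^{-1}p(l)q^l$,
every $G$ holomorphic for $|q|^2<|x|<1$ satisfies
\[
   \mu(G(x))-\alpha^{-1}\mu(G(qx))=\alpha^{-1}\big(p(\theta)G\big)(q).
\]
For $G=x^iAW$ this reads
\begin{equation}\label{rec}
   \mu(x^iAW)-\alpha^{-1}q^i\mu(x^iBW)=\alpha^{-1}q^i\,\tilde p(i),
\end{equation}
where $\tilde p(i):=\big(p(i+\theta)(AW)\big)(q)$.  As $AW$ does not
vanish at $q$, the polynomial $\tilde p$ is non-zero and has the same
degree as $p$.  Multiply~\eqref{rec} by $y^{-i-1}$ and sum over
$i\ge0$.  The left hand side becomes $\mathscr LM$ minus a polynomial,
and the right hand side becomes a rational function whose only pole
is at $q$, of order $1+\deg p$.  This defines $\rho$.

Suppose that $\mathscr LR=\rho$ with $R$ rational, and put $H=R/W$.
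Then
\[
   H(y)-(\alpha q)^{-1}H(y/q)=\frac{\rho(y)}{A(y)W(y)}.
\]
The right hand side has exactly one pole in $q^{\Z}$.  Hence $H$ has a
pole in $q^{\Z}$.  Let $i_1$ be the least and $i_2$ the greatest
integer $i$ such that $q^i$ is a pole of $H$.  The left hand side
then has poles at both $q^{i_1}$ and $q^{i_2+1}$, a contradiction.
\eop

\medskip
\noindent{\bf Proof of Proposition~\ref{prop:nonzero}.}  Let $g$ be
the largest integer with $0\le g<N$ and $\Delta_g\ne0$.  There is a
monic polynomial $\phi$ of degree $g$ with $\mu(x^i\phi W)=0$ for
$0\le i<g$.  Suppose that this vanishing holds for all $0\le i<\ell$.
If $\psi$ is the polynomial part of $\phi M$, then
$M-\psi/\phi=O(y^{-\ell-g-1})$ at infinity.  Hence
\[
   \rho-\mathscr L(\psi/\phi)=\mathscr L(M-\psi/\phi)=O(y^{1-\ell-g}).
\]
By Lemma~\ref{lem:qdiff}, the left hand side is a non-zero rational
function.  Its denominator divides $\phi(y)\phi(y/q)(y-q)^k$, so
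$\ell+g-1\le2g+k$.

There is therefore a least $\ell$ with $\mu(x^\ell\phi W)\ne0$, and
$g\le\ell\le g+k+1$.  In the basis
$1,x,\dots,x^{g-1},\phi,x\phi,\dots,x^{\ell-g}\phi$, the matrix of the
form $(u,u')\mapsto\mu(uu'W)$ is block diagonal, and its second block
is triangular with respect to the antidiagonal.  Thus
\[
   \Delta_{\ell+1}=\pm\Delta_g\,\mu(x^\ell\phi W)^{\ell+1-g}\ne0.
\]
The choice of $g$ forces $\ell+1\ge N$, and
$\ell+1\le g+k+2\le N+k+1$. \eop

\section{Cyclotomic Denominators}\label{sect:denom}
In this section we regard $\alpha$ and $X$ as indeterminates, with
$\beta=Q/\alpha$ and $q=Q\alpha^{-2}$.  The functional $\mu$ is
defined by linearity from its values $\mu_l$ and $y_j$.  The original
$\Delta_h$ is recovered by specialization.

Put $x_j=q^{-j}$.  For $i\ge0$, we have the partial fraction expansion
\begin{equation}\label{Wpf}
   x^iW=L_i(x)+\sum_{j\in J}\frac{w_jx_j^i}{1-q^jx},\qquad
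   w_j:=x_j^{-b}\prod_{j'\in J\setminus\{j\}}\frac1{1-q^{j'-j}}.
\end{equation}
Here $L_i$ is the sum of the principal part at $0$ and the polynomial
part at $\infty$.  It is a Laurent polynomial over $\Z[q^{\pm1}]$, and
it involves $x^l$ only if
\begin{equation}\label{support}
   i-b\le l<0\qquad\text{or}\qquad 0\le l\le i-b-N.
\end{equation}
It follows that $\Delta_h$ is a polynomial in $X$ of degree at most
$h$, whose coefficients are elements of $\Z[\alpha^{\pm1}]$ divided by
products of cyclotomic polynomials in $\alpha$.

Fix a cyclotomic polynomial $\Phi(\alpha)$.  Let $v$ be the
$\Phi$-adic valuation on $\Q(\alpha,X)$, and call an element
\emph{integral} if its valuation is non-negative.  Let $d$ be the
order of $q$ modulo $\Phi$.  For $m\ne0$, the valuation $v(1-q^m)$ is
$1$ if $d\mid m$, and $0$ otherwise.  The polynomials $\Phi$ belonging
to a given $d$ have total degree $2\varphi(d)$.

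\begin{Def}
We call $\Phi$ \emph{exceptional} if $\omega_l\equiv1\bmod\Phi$ for
some $l\in\Z$, and \emph{ordinary} otherwise.
\end{Def}

If $\Phi$ is ordinary, all $\mu_l$ are integral.  In any case
$v(\mu_l)\ge-1$.  If $\omega_l\equiv1$, then
$\alpha^{2l+1}\equiv Q^l$.  The order $f$ of $\alpha^2$ modulo $\Phi$
is then odd and divides $2l+1$, so
\begin{equation}\label{far}
   |2l+1|\ge f.
\end{equation}
Write $\Phi_e$ for the $e$th cyclotomic polynomial.  For $\tau=1$, an
exceptional $\Phi$ is thus $\Phi_f$ or $\Phi_{2f}$ with $f$ odd.  For
$\tau=2$, the exceptional polynomials are exactly the $\Phi_d$ with
$d$ odd, and $f=d$.

Partition $J$ into residue classes $C$ modulo $d$, and put $s_C=|C|$.
Write $u_+=\max(u,0)$ and
\[
   \sigma(\kappa):=(\kappa+\tau)(N-\tau d)_+
   +\frac{(N-(\kappa+2\tau)d)_+^2}{4d}.
\]
Let $\iota$ be $0$ if $\tau=1$, and the number of classes with $s_C=2$
if $\tau=2$.

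\begin{Lem}\label{lem:local}
Let $h$ satisfy~\eqref{range}.  If $\Phi$ is ordinary, then
$-v(\Delta_h)\le\sigma(k)+\iota$.  If $\Phi$ is exceptional, then
\[
   -v(\Delta_h)\le
   \min\{\sigma(k)+(N-f)_+,\ \sigma(k-1)+N\}+O(1).
\]
\end{Lem}
\noindent{\bf Proof.}  Call $j\in J$ \emph{inner} if $-d\le j<d$, and
\emph{outer} otherwise.  Each class contains $\min(s_C,\tau)$ inner
elements.  We have $v(y_j)\ge-k$ for all $j$, and $y_j$ is integral if
$j$ is inner.

Suppose that $\tau=2$ and $\Phi$ is exceptional.  Then
$\alpha^d\equiv1$, so $S_{d-m}\equiv-S_m$ and $t_{d-m}\equiv-t_m$ for
$0<m<d$.  Hence $T_{d-1-j}\equiv T_j$ for $0\le j<d$, that is,
\begin{equation}\label{reflect}
   y_{j-d}\equiv y_j\bmod\Phi,\qquad 0\le j<d.
\end{equation}

Returning to the general case, choose an inner element $j_C$ in each
class.  For $j\in C\setminus\{j_C\}$, put
$\lambda_j=w_j(y_j-y_{j_C})$.  Since $v(w_j)=1-s_C$, we have
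\begin{equation}\label{lambda}
   -v(\lambda_j)\le\begin{cases}
   s_C-1+k&\text{always},\\
   s_C-1&\text{if $j$ is inner},\\
   s_C-2&\text{if $j$ is inner and $\Phi$ is exceptional}.
   \end{cases}
\end{equation}
The last two cases occur only for $\tau=2$, and the last one
uses~\eqref{reflect}.  By~\eqref{Wpf},
\[
   M_i=M_i'+\sum_C\sum_{j\in C\setminus\{j_C\}}\lambda_jx_j^i,\qquad
   M_i':=\mu(L_i)+\sum_Cy_{j_C}\sum_{j\in C}w_jx_j^i.
\]
Up to a unit, $\sum_{j\in C}w_jx_j^i$ is the divided difference, at
the nodes $x_j$ with $j\in C$, of the function
$x^{i-b-1}\prod_{j'\in J\setminus C}(1-q^{j'}x)^{-1}$.  The denominator
of this function is a unit at those nodes, so the divided difference
is integral.

Consequently the matrix $M'=(M'_{r+s})_{0\le r,s<h}$ is integral if
$\Phi$ is ordinary.  If $\Phi$ is exceptional, its entries have
valuation at least $-1$.  By~\eqref{support} and~\eqref{far}, row $r$
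is then integral unless
\[
   r\le b-\frac{f+1}2\qquad\text{or}\qquad
   r\ge\frac{f-1}2+b+N-(h-1).
\]
There are at most $(N-f)_++O(1)$ such rows.

For a set $I$ of indices other than the $j_C$, let $\Xi_I$ be the
matrix with columns $(x_j^r)_{0\le r<h}$, $j\in I$.  The expansion of
a determinant under perturbations of rank one gives
\begin{equation}\label{expand}
   \Delta_h=\sum_I(-1)^{|I|}\prod_{j\in I}\lambda_j\cdot
   \det\begin{pmatrix}M'&\Xi_I\\ \Xi_I^{\mathsf T}&0\end{pmatrix}.
\end{equation}
Replace the columns of $\Xi_I$ by their successive divided
differences, which are integral, and do likewise with the rows of
$\Xi_I^{\mathsf T}$.  This extracts the square of the Vandermonde
determinant of the $x_j$, $j\in I$.  That square has valuation
$\sum_Cu_C(u_C-1)$, where $u_C=|I\cap C|$.  What remains is an
integral combination of minors of $M'$ of order $h-|I|$.  So the term
of~\eqref{expand} indexed by $I$ has valuation at least
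$-\sum_CE_C-E'$, where
\[
   E_C:=-\sum_{j\in I\cap C}v(\lambda_j)-u_C(u_C-1).
\]
Here $E'=0$ if $\Phi$ is ordinary, and
$E'=\min\{h-|I|,\ (N-f)_++O(1)\}$ if $\Phi$ is exceptional.

By~\eqref{lambda}, $E_C\le u_C(k+s_C-u_C)$.  We use this bound when
$u_C\le(s_C-\tau)_+$.  Otherwise $\tau=2$, $s_C\ge2$ and
$I\cap C=C\setminus\{j_C\}$.  In that case~\eqref{lambda} gives
\[
   E_C\le(s_C-2)(k+2)+3-s_C,
\]
with $3$ replaced by $2$ if $\Phi$ is exceptional.  Thus there is
always an integer $u$ with $0\le u\le\min\{u_C,(s_C-\tau)_+\}$ and
$E_C\le u(k+s_C-u)$, except that we must add $1$ when $\tau=2$,
$s_C=2$ and $\Phi$ is ordinary.  When we use $E'\le h-|I|$, we absorb
$-|I|$ by replacing $k$ with $k-1$.

It remains to show that, for $\kappa\ge0$,
\begin{equation}\label{max}
   \sum_C\ \max_{0\le u\le(s_C-\tau)_+}u(\kappa+s_C-u)\le\sigma(\kappa).
\end{equation}
Classes with $s_C<\tau$ contribute nothing.  For the others, write
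$u=s_C-\tau-i$ with $i\ge0$, so that
\[
   u(\kappa+s_C-u)=(\kappa+\tau)(s_C-\tau)+i(s_C-\kappa-2\tau-i).
\]
The first terms sum to $(\kappa+\tau)(N-\tau d)_+$.  Let
$a=\lfloor N/d\rfloor-\kappa-2\tau$, so that $s_C-\kappa-2\tau$ is $a$
or $a+1$.  If $a<0$, the second terms are at most $0$.  If $a\ge0$,
there are $d$ classes, and every second term is maximized by
$i=\lceil a/2\rceil$.  Their sum is then
\[
   i\big(N-(\kappa+2\tau)d-di\big)\le\frac{(N-(\kappa+2\tau)d)^2}{4d}.
\]
This proves~\eqref{max}. \eop

\medskip
For small $d$, a better bound comes from writing every entry of the
determinant as a single Gaussian binomial transform.

\begin{Lem}\label{lem:small}
If $\Phi$ is ordinary and $h\ge N$, then $-v(\Delta_h)\le kh$.
\end{Lem}
\noindent{\bf Proof.}  Write $J=\{j_0,\dots,j_1\}$ and put
\[
   \phi_r=\prod_{i=0}^{r-1}(1-q^{j_0+i}x),\qquad
   \psi_s=\prod_{i=0}^{s-1}(1-q^{j_1-i}x).
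\]
Up to a unit, $\Delta_h=\det(\mu(\phi_r\psi_sW))_{0\le r,s<h}$.  Let
$m=r+s-N$.  The function $x^b\phi_r\psi_sW$ is a product of $m$
consecutive factors $1-q^jx$ if $m\ge0$, and the reciprocal of a
product of $|m|$ such factors if $m<0$.  We claim that
\begin{equation}\label{entry}
   v\big(\mu(\phi_r\psi_sW)\big)\ge\lfloor m/d\rfloor-k+1.
\end{equation}

If $m<0$, expand in partial fractions as in~\eqref{Wpf}.  The Laurent
part makes an integral contribution.  The coefficient of each
fraction has valuation at least $1-\lceil|m|/d\rceil$, and
$v(y_j)\ge-k$.  This gives~\eqref{entry}.

If $m\ge0$, note that a product of $d$ consecutive factors is
congruent to $1-x^d$ modulo $\Phi$.  So $\phi_r\psi_sW$ is an integral
combination of terms $\Phi^{\lfloor m/d\rfloor-i}x^l(x^d-1)^i$ with
$0\le i\le\lfloor m/d\rfloor$.  Now $\mu(x^l(x^d-1)^i)$ is the $i$th
difference at $t=0$ of
\[
   \mu_{l+dt}=p(l+dt)\,
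   \frac{\omega_l(1+\eta)^t}{1-\omega_l(1+\eta)^t},\qquad\eta:=q^d-1.
\]
Since $1-\omega_l$ is a unit and $v(\eta)=1$, we may expand
$\Phi$-adically in powers of $\eta$.  The coefficient of $\eta^e$ is a
polynomial in $t$ of degree at most $e+k-1$, with integral
coefficients.  The $i$th difference therefore has valuation at least
$i-k+1$, and~\eqref{entry} follows.

Finally, $\lfloor m/d\rfloor\ge(m-d+1)/d$.  Summing~\eqref{entry} over
the entries in any term of the determinant gives
\[
   v(\Delta_h)\ge\frac{h(h-1)-hN-h(d-1)}d-(k-1)h
   =\frac{h(h-N)}d-kh,
\]
which is at least $-kh$. \eop

\medskip
\noindent{\bf Proof of Proposition~\ref{prop:denom}.}  Let
$\nu(\Phi)=\max(0,-v(\Delta_h))$.  By~\eqref{Wpf},~\eqref{support}
and~\eqref{far}, $\nu(\Phi)=0$ unless $d\le2N+O(1)$.  By
Lemma~\ref{lem:local}, $\nu(\Phi)=O(n^2/d)$.  Gauss's lemma shows that
\[
   \Delta_h\prod_\Phi\Phi(\alpha)^{\nu(\Phi)}\in\Z[\alpha^{\pm1},X].
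\]
Now specialize $\alpha$ and $X$ to their values in $K$.  Choose a
positive integer $D_0$ such that $D_0X$ is an algebraic integer, and
put $D=D_0^h\prod_\Phi\Phi(\alpha)^{\nu(\Phi)}$.  As $\alpha$ is a
unit, $D\Delta_h$ is an algebraic integer.  The formula
$\Phi_e(z)=\pm\prod_{m\mid e}(1-z^m)^{\pm1}$, in which the exponents
may also be $0$, gives $\log|\Phi_e(z)|=O(1)$ for fixed $|z|<1$.
Since cyclotomic polynomials are reciprocal up to sign, it follows
that $|\Phi(\alpha)\Phi(\beta)|=|\alpha|^{\deg\Phi}e^{O(1)}$.  Hence
\[
   \log|D\bar D|=\log|\alpha|\sum_\Phi\nu(\Phi)\deg\Phi+O(n^2\log n).
\]

We estimate the sum by partial summation, using the classical
formulas
\[
   \sum_{d\le z}\varphi(d)\sim\frac{3z^2}{\pi^2},\qquad
   \sum_{d\le z,\ d\text{ odd}}\varphi(d)\sim\frac{2z^2}{\pi^2}.
\]
The terms $O(1)$ in our bounds for $\nu(\Phi)$ contribute $O(n^2)$ in
all, and those $\Phi$ with $d\le\varepsilon n$ contribute
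$O(\varepsilon n^3)$.

Let $\tau=1$.  By Lemma~\ref{lem:local},
\[
   \nu(\Phi)\le4(n-d)_++\frac{(n-5d)_+^2}{4d}+O(1),
\]
with an additional $(n-f)_+$ if $\Phi$ is $\Phi_f$ or $\Phi_{2f}$ for
an odd $f$.  These two polynomials have total degree $2\varphi(f)$.
Thus $n^{-3}\sum\nu(\Phi)\deg\Phi$ is at most $o(1)$ plus
\begin{multline*}
   \frac{12}{\pi^2}\int_0^1\Big(4\xi(1-\xi)
   +\frac{(1-5\xi)_+^2}4\Big)d\xi
   +\frac8{\pi^2}\int_0^1\xi(1-\xi)\,d\xi\\
   =\frac{12}{\pi^2}\Big(\frac23+\frac1{60}\Big)+\frac4{3\pi^2}=c_1.
\end{multline*}

Let $\tau=2$, and put $\xi=d/n$.  The number $\iota$ is $0$ for
$\xi\le2/3$, is $3d-2n$ for $2/3\le\xi\le1$, and is $(2n-d)_+$ for
$\xi\ge1$.  For ordinary $\Phi$, we use Lemma~\ref{lem:small} if
$\xi\le2/7$ and Lemma~\ref{lem:local} otherwise.  For exceptional
$\Phi$, we use the second bound in the minimum of
Lemma~\ref{lem:local} if $\xi\le2/3$, and the first otherwise.  This
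gives $\nu(\Phi)\le n\nu_0(\xi)+O(1)$ in the ordinary case and
$\nu(\Phi)\le n\nu_1(\xi)+O(1)$ in the exceptional case, where both
functions vanish for $\xi>2$ and
\begin{align*}
   \nu_0(\xi)&=\begin{cases}
   10,&0<\xi\le2/7,\\
   14-14\xi,&2/7<\xi\le2/3,\\
   12-11\xi,&2/3<\xi\le1,\\
   2-\xi,&1<\xi\le2,\end{cases}\\
   \nu_1(\xi)&=\begin{cases}
   14-12\xi+(2-8\xi)_+^2/(4\xi),&0<\xi\le2/3,\\
   16-15\xi,&2/3<\xi\le1,\\
   2-\xi,&1<\xi\le2.\end{cases}
\end{align*}
Integrating piece by piece, we find
\begin{align*}
   \int_0^2\xi\nu_0(\xi)\,d\xi
   &=\frac{20}{49}+\Big(\frac{140}{81}-\frac{68}{147}\Big)
   +\frac{61}{81}+\frac23=\frac{85}{27}-\frac8{147},\\
   \int_0^2\xi\nu_1(\xi)\,d\xi
   &=\Big(\frac{52}{27}+\frac1{12}\Big)+\frac{25}{27}+\frac23
   =\frac{389}{108}.
\end{align*}
Among the $\Phi$ with $d\le z$, the exceptional ones have total degree
asymptotic to $2z^2/\pi^2$, and the ordinary ones have total degree
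asymptotic to $4z^2/\pi^2$.  Thus $n^{-3}\sum\nu(\Phi)\deg\Phi$ is at
most $o(1)$ plus
\[
   \frac8{\pi^2}\Big(\frac{85}{27}-\frac8{147}\Big)
   +\frac4{\pi^2}\cdot\frac{389}{108}=c_2.
\]
This proves Proposition~\ref{prop:denom}, and with it
Theorem~\ref{thm:main}. \eop

\section{Final Remarks}
The two halves of Theorem~\ref{thm:main} differ because
$S_{-m}=-Q^mS_m$.  For $Q=1$, the poles of $W$ may lie on both sides
of the annulus $|q|<|x|<1$.  For $Q=-1$, a pole on the inner side
would bring in the alternating companion of $X$, about which we have
assumed nothing.  If we take $k=5$ and $Q=-1$, the estimates above
replace $c_1$ by about $1.37$, which exceeds $1$.  So our argument
does not decide whether $\zeta_F(5)$ is irrational.  That question
remains open, as do the cases $s\ge7$ of~\eqref{open}.

The proof of Proposition~\ref{prop:dual} uses $\bar X=-X$, and not
merely $X\in K$.  For this reason we obtain linear independence over
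$\Q$ only.  It would be of interest to know whether $\zeta_F(3)$, like
$\zeta_F(1)$, lies outside $\Q(\sqrt5)$.

\end{document}
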